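\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\def\RR{\mathbb{R}}\def\CC{\mathbb{C}}\def\ZZ{\mathbb{Z}}\def\PP{\mathbb{P}}
\def\cC{\mathcal{C}}\def\cL{\mathcal{L}}\def\cO{\mathcal{O}}\def\cZ{\mathcal{Z}}
\def\sS{\mathscr{S}}\def\sD{\mathscr{D}}
\def\ay{\mathbf{i}}\def\db{\bar{\partial}}\def\dd{\mathfrak{d}}
\DeclareMathOperator{\Res}{Res}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Sym}{Sym}

\begin{document}

\title{Zeroes of higher normal functions as a joint spectrum}
\author{Claude}
\date{Autonomous unpublished manuscript}

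\begin{abstract}
A lattice polygon with $g$ interior points determines a $g$-parameter family of curves, a $K_2$-class on them, and a family of difference operators. We show that for $\hbar=2\pi$ the operator has $g$ independent square-integrable solutions at the zeroes of the higher normal function, and $g-1$ everywhere else. Our main theorem is that the resulting Slater determinants, one for each zero, form an orthogonal basis of $\bigwedge^gL^2(\RR)$. Thus the quantum Hamiltonians of the polygon, in separated variables, are essentially self-adjoint, and their joint spectrum is simple and equal to the zero locus of the normal function. All of these zeroes are real and simple. There is no restriction on the polygon, the genus, or the region of moduli. The case $g=1$ is the identity predicted by Doran, Kerr and Sinha Babu.
\end{abstract}
\maketitle

\section{Introduction}\label{S1}

A convex lattice polygon $\Delta$ with $g\geq1$ interior lattice points gives rise to a family of curves of genus $g$, mirror to a toric Calabi-Yau threefold. Algebraic geometry attaches to this family the symbol $\{-x_1,-x_2\}\in K_2$ and its \emph{higher normal function} $\nu$, a transcendental section of the bundle of Jacobians. Physics attaches to it a difference operator, the \emph{quantum curve}, and an integrable system with $g$ Hamiltonians. Starting from the conjectures of \cite{GHM,CGM}, Doran, Kerr and Sinha Babu \cite{DKS} predicted that for $g=1$ and $\hbar=2\pi$ the spectrum of the operator is the zero locus of $\nu$. For $15$ of the $16$ reflexive polygons they showed that every zero is an eigenvalue, and that a density-one set of eigenvalues are zeroes.

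For $g>1$ the zeroes of $\nu$ should be isolated points in a $g$-dimensional moduli space, and the object to compare them with is the \emph{joint} spectrum of the integrable system. Exact quantization conditions for the systems of Goncharov and Kenyon \cite{GK} were conjectured, and tested numerically, in \cite{FHM}. In genus two, Mari\~no and Zakany \cite{MZ,Za} gave evidence that these conditions single out the moduli where the quantum curve has a solution of unusually fast decay. Such solutions were built at the zeroes of $\nu$, for hyperelliptic families, in \cite[\S3.2]{DKS}, where $\nu=0$ is expected to correspond to the exact quantization conditions. The purpose of this paper is to prove, for every polygon, that the zeroes of $\nu$ are a joint spectrum and that the corresponding eigenfunctions are complete.

Let $m^{(1)}=0,m^{(2)},\ldots,m^{(g)}$ be the interior lattice points of $\Delta$. Put $P_j:=x^{m^{(j)}}$, and $P_\xi:=\sum_j\xi_jP_j$ for $\xi\in\CC^g$. Fix a real Laurent polynomial $F_0(x_1,x_2)$ with Newton polygon $\Delta$ \emph{whose edge polynomials have only negative real roots}, and set
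\[
F_a:=F_0+P_a\qquad(a\in\CC^g).
\]
The integrally tempered case of \cite{DKS} is the one in which all these roots are $-1$. Write $\cC_a$ for the toric compactification of $\{F_a=0\}$, which may be singular or nonreduced. The symbol defines a line bundle $\cL_a$ on $\cC_a$ (\S\ref{S2b}), whose class is $\pm\nu(a)$ when $F_0$ is integrally tempered and $\cC_a$ is smooth. So the zero locus of the normal function, extended across the discriminant, is
\[
\cZ:=\{a\in\CC^g\mid\cL_a\cong\cO_{\cC_a}\}.
\]

On the other side, let $\hat{x}_1=e^r$ and $\hat{x}_2=e^{-2\pi\ay\partial_r}$ act on the space $\sS\subset L^2(\RR)$ of entire test functions defined in \S\ref{S2a}. For a Laurent polynomial $P$ we write $\hat{P}:=P(-\hat{x}_1,-\hat{x}_2)$. (For $g=1$, the operator of \cite{DKS} is $-\hat{F}_0$.) Let $V_a$ be the space of weak solutions $\phi\in L^2(\RR)$ of $\hat{F}_a\phi=0$.

\begin{thma}[Theorems \ref{t1} and \ref{t2}]
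For every $a\in\CC^g$ we have $V_a\cong H^0(\cC_a,\omega_{\cC_a}\otimes\cL_a)$. This space has dimension $g$ if $a\in\cZ$, and $g-1$ otherwise. Every point of $\cZ$ is real, and is a simple zero.
\end{thma}

At $a\in\cZ$, a trivialization of $\cL_a$ produces a distinguished solution $\psi_a$, and $\hat{P}_1\psi_a,\ldots,\hat{P}_g\psi_a$ is a basis of $V_a$. Form the Slater determinant
\[
\Psi_a(r_1,\ldots,r_g):=\det\big((\hat{P}_j\psi_a)(r_i)\big)_{i,j}\in{\textstyle\bigwedge^g}L^2(\RR).
\]
To describe the operators it diagonalizes, note that $g$ general points $x^{(1)},\ldots,x^{(g)}$ of the torus lie on a unique $\cC_a$. Its moduli are $a_k=D_k/D_0$, where $D_0:=\det(P_j(x^{(i)}))$, and $D_k$ is obtained from $D_0$ by putting $-F_0$ in place of $P_k$. These ratios are the Hamiltonians of the system in separated variables. Enriquez and Rubtsov \cite{ER} and Babelon and Talon \cite{BT} showed that the quantized ratios commute as elements of a skew field. We obtain their spectral theory.

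\begin{thmb}[Theorems \ref{t3} and \ref{t4}]
The $\{\Psi_a\}_{a\in\cZ}$ form an orthogonal basis of $\bigwedge^gL^2(\RR)$. The Hamiltonians $H_k=\hat{D}_k\hat{D}_0^{-1}$ are essentially self-adjoint on $\hat{D}_0(\Sym^g\sS)$, their closures commute strongly, and $H_k\Psi_a=a_k\Psi_a$. In particular their joint spectrum is discrete, simple, and equal to $\cZ$.
\end{thmb}

For example, the normal function of the plane quartics
\[
x_1^{-1}x_2^{-1}(1+x_1+x_2)^4+a_1+a_2x_1+a_3x_2=0
\]
vanishes only at real points of $\CC^3$, and its zeroes index a basis for three fermions on a line. In general $\cZ$ is Zariski dense (Corollary \ref{c1}). For $g=1$ we obtain the prediction of \cite{DKS} for all $16$ polygons and all eigenvalues (Corollary \ref{c2}).

Theorem A is proved in \S\ref{S2} by matching the growth of a solution with the poles of a section of $\cL_a$. In \S\ref{S3} we realize $\hat{F}_a$ as a linear pencil of Fredholm operators of index $1-g$, which fails to be injective exactly on $\cZ$. A generic $g$-parameter pencil of maps $\CC^{n-g+1}\to\CC^n$ drops rank at $\binom{n}{g}=\dim\bigwedge^g\CC^n$ points \cite{BSS}, and Theorem B is an infinite-dimensional counterpart of this count. Its proof, in \S\ref{S4}, is a residue calculation on $\CC^g$. The difficulty lies at infinity, where the curves degenerate in every possible way. We avoid analyzing these degenerations by bounding the resolvent of the pencil by the complex Hessian of a slowly growing plurisubharmonic function (Proposition \ref{p3}).

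Everything here takes place at $\hbar=2\pi$ and in separated variables; we do not construct a unitary passage to the cluster coordinates of \cite{GK,FHM}. Inner products are linear in the first slot, $\|\cdot\|$ is the $L^2$ or operator norm, and $c,C$ are positive constants which may change from line to line.

\section{Square-integrable solutions and the regulator}\label{S2}

\subsection{Quantum curves at $\hbar=2\pi$}\label{S2a}

Let $\sS$ be the space of entire functions $\psi$ for which $e^{N|\Re z|}\psi(z)$ is bounded on $|\Im z|\leq N$, for every $N$. Call an entire function \emph{moderate} if on each horizontal strip it is $O(e^{C|\Re z|})$ for some $C$. With $\hat{y}:=-2\pi\ay\partial_r$ and $\mu\in\RR^2$, the operator $E_\mu:=e^{\mu_1r+\mu_2\hat{y}}$ acts on entire functions by
\[
(E_\mu\psi)(z)=e^{-\pi\ay\mu_1\mu_2}e^{\mu_1z}\psi(z-2\pi\ay\mu_2).
\]
We abbreviate $Y:=\hat{x}_2=E_{(0,1)}$. A shift of contour shows that $E_\mu$ is symmetric on $\sS$, and that $\|E_{(\mu+\mu')/2}\psi\|^2=|\langle E_\mu\psi,E_{\mu'}\psi\rangle|$. Hence
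\begin{equation}\label{e1}
\mu\mapsto\log\|E_\mu\psi\|\quad\text{is convex.}
\end{equation}
For $\mu$ in a given convex set, this only requires $\psi$ to be holomorphic and rapidly decreasing on the strip swept out by the lines $\Im z=-2\pi\mu_2$.

The quantized monomials $U_m:=(-\hat{x}_1)^{m_1}(-\hat{x}_2)^{m_2}$, $m\in\ZZ^2$, commute. We have $U_m=E_m$ for $m\in2\ZZ^2$, and $U_m=-E_m$ otherwise. Writing $\bar{P}$ for $P$ with conjugated coefficients, we get the identity on which the whole paper depends:
\begin{equation}\label{e2}
\langle\hat{P}\phi,\hat{Q}\psi\rangle=\langle\hat{\bar{Q}}\phi,\hat{\bar{P}}\psi\rangle\qquad(\phi,\psi\in\sS).
\end{equation}
In particular
\begin{equation}\label{e3}
\|\hat{\bar{P}}\psi\|=\|\hat{P}\psi\|,\qquad\|\hat{F}_a\psi\|^2=\|\hat{F}_{\Re a}\psi\|^2+\|\hat{P}_{\Im a}\psi\|^2.
\end{equation}

The suitably scaled Fourier transform and multiplication by $e^{\ay r^2/4\pi}$ are unitary, preserve $\sS$, and permute the $U_m$ through generators of $\mathrm{SL}_2(\ZZ)$. The symbol $\{-x_1,-x_2\}$ is also invariant under $\mathrm{SL}_2(\ZZ)$. So we may choose toric coordinates, once and for all, in which
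\begin{equation}\label{e4}
\textit{the lattice points of $\Delta$ have distinct second coordinates.}
\end{equation}
Then $F_a=\sum_{k=k_-}^{k_+}c_k(x_1)x_2^k$, where $k_-<0<k_+$, each $c_k$ is a multiple of a monomial, and $c_{k_\pm}\neq0$. Set
\[
V_a:=\{\phi\in L^2(\RR)\mid\langle\phi,\hat{F}_{\bar{a}}\psi\rangle=0\text{ for all }\psi\in\sS\}.
\]
By a \emph{Gaussian} we mean a function $\alpha e^{-r^2+\beta r}$ with $\alpha,\beta\in\CC$.

\begin{lem}\label{l1}
\textup{(i)} For each Gaussian $\theta$ and $k_-\leq k\leq k_+$, we have $\|Y^k(\theta\psi)\|\leq C(\|\hat{F}_0\psi\|+\|\psi\|)$ on $\sS$.

\textup{(ii)} $V_a$ consists of the moderate solutions of $\hat{F}_a\phi=0$ which are square-integrable on $\RR$.
\end{lem}

\begin{proof}
We have $\theta\hat{F}_a=\sum_kY^k\theta_k$, where $\theta_k(r):=(-1)^kc_k(-e^r)\theta(r+2\pi\ay k)$ is again a Gaussian. Every Gaussian occurs as $\theta_{k_+}$. Let $1_+$ be the spectral projection to $\hat{y}\geq0$. Applying $1_+Y^{s-k_+}$ gives
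\begin{equation}\label{e5}
\|1_+Y^s(\theta_{k_+}\psi)\|\leq\|1_+Y^{s-k_+}(\theta\hat{F}_a\psi)\|+\sum_{k<k_+}\|1_+Y^{s-1}(\theta_k\psi)\|.
\end{equation}
For $s\leq k_+$ the first term on the right is at most $C\|\hat{F}_a\psi\|$. Induction from $s=0$, together with the same argument for $\hat{y}\leq0$ and $k_-$, proves (i).

If $\phi\in V_a$, testing against $\bar{\theta}\sS$ shows that $\sum_kY^k(\theta_k\phi)$ vanishes almost everywhere in the Fourier representation. So \eqref{e5} holds for $\phi$ and all $s\geq1$, without the first term on the right. Take the Gaussian $e^{-(r-u)^2}$ with $u\in\RR$. Those arising from it in $s$ steps are bounded on $\RR$ by $e^{C_s(1+|u|)}$, so
\[
\|Y^s(e^{-(r-u)^2}\phi)\|\leq e^{C_s(1+|u|)}\|\phi\|\qquad(s\in\ZZ).
\]
By Fourier inversion $e^{-(z-u)^2}\phi$ is entire, with a bound of the same form on each strip. Evaluating at $\Re z=u$ shows that $\phi$ is moderate. For moderate functions, the weak and pointwise equations are equivalent by a shift of contour.
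\end{proof}

\subsection{The line bundle of the symbol}\label{S2b}

Following Beilinson and Deligne \cite{Be,De}, define a line bundle $\cL$ on $(\CC^*)^2$ by means of the covering $(z,x_2)\mapsto(-e^z,x_2)$. Its sections are the holomorphic functions upstairs with
\begin{equation}\label{e6}
\chi(z-2\pi\ay,x_2)=-x_2\,\chi(z,x_2),
\end{equation}
and it carries the connection $\nabla=d-\tfrac{\ay}{2\pi}z\tfrac{dx_2}{x_2}$.

Let $\PP_\Delta$ be a smooth toric surface refining the normal fan of $\Delta$, and let the divisor $\cC_a$ be the closure of $\cC_a^*:=\{F_a=0\}\subset(\CC^*)^2$. It has arithmetic genus $g$ and avoids the torus-fixed points. It meets the toric boundary in a finite set independent of $a$, with one point for each root of each edge polynomial. We now extend $\cL$ across such a point $p$.

Let $n=(n_1,d)$ be the primitive vector along the edge, with $d>0$; this is possible by \eqref{e4}. Near $p$ put $w:=\log(-x^n)$. By our hypothesis on the roots, the branch can be chosen with $w_0:=w(p)$ \emph{real}. Let $\sigma=1$ if $x_1(p)=\infty$ and $\sigma=-1$ if $x_1(p)=0$, and choose a local equation $t$ of the boundary with $t^d=(-x_1)^{-\sigma}$. Then $(t,w)$ are coordinates at $p$, and
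\[
x_2=\epsilon\,t^{\sigma n_1}e^{w/d}\quad\text{for a constant $\epsilon$ with }\epsilon^d=(-1)^{n_1+1}.
\]
The preimage of a small polydisc minus $\{t=0\}$ has $d$ components. They are indexed by the $d^{\text{th}}$ roots of unity $\zeta$, with $t=\zeta e^{-\sigma z/d}$ on the $\zeta^{\text{th}}$. On this component set
\[
e_p:=\varepsilon_\zeta K(z,w),\qquad K(z,w):=\exp\big(\tfrac{\ay}{2\pi d}(zw-\tfrac{1}{2}n_1z^2)\big).
\]
Since $K(z-2\pi\ay,w)=e^{(w-n_1z+\pi\ay n_1)/d}K(z,w)$, condition \eqref{e6} for $e_p$ reads
\begin{equation}\label{e7}
\varepsilon_{\zeta'}=-\epsilon\,e^{-\pi\ay n_1/d}\,\zeta^{\sigma n_1}\varepsilon_\zeta,\qquad\zeta':=\zeta e^{-2\pi\ay\sigma/d}.
\end{equation}
The product of these $d$ multipliers is $(-1)^{(d-1)(n_1+1)}=1$, because $n$ is primitive. So \eqref{e7} has a solution with all $|\varepsilon_\zeta|=1$, and $e_p$ is a frame of $\cL$. Differentiating, we find
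\begin{equation}\label{e8}
\nabla e_p=-\tfrac{\ay\sigma}{2\pi}\,w\,\tfrac{dt}{t}\,e_p.
\end{equation}

\begin{defn}
Extend $\cL$ across each $p$ by means of the frame $e_p$. Let $\cL_a$ be the restriction of this bundle to $\cC_a$, and $\cZ$ the set of $a$ for which $\cL_a$ is trivial. A point $a\in\cZ$ is a \emph{simple zero} if, for every $\xi\neq0$, the bundle is nontrivial on the first-order deformation of $\cC_a$ in the direction $\xi$.
\end{defn}

\begin{lem}\label{l2}
\textup{(i)} If $F_0$ is integrally tempered and $\cC_a$ is smooth, then $[\cL_a]=\pm\nu(a)$. A simple zero is then a point where $\nu$ meets the zero section transversely.

\textup{(ii)} In general, $h^0(\cL_a^{\pm1})$ is $1$ for $a\in\cZ$ and $0$ otherwise. Accordingly $h^0(\omega_{\cC_a}\otimes\cL_a)$ is $g$ or $g-1$.
\end{lem}

\begin{proof}
(i) Here $w(p)=0$, so $\nabla$ is holomorphic on $\cC_a$ by \eqref{e8}. Its flat sections are $\exp(\tfrac{\ay}{2\pi}\int z\tfrac{dx_2}{x_2})$. By \eqref{e6}, their monodromy on a loop $\gamma$ based at $p_0$ is $\exp(\tfrac{\ay}{2\pi}R_\gamma)$, where
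\[
\textstyle R_\gamma=\int_\gamma\log(-x_1)\tfrac{dx_2}{x_2}-\log(-x_2(p_0))\int_\gamma\tfrac{dx_1}{x_1}
\]
is the regulator period of $\{-x_1,-x_2\}$. By definition \cite[\S2.3]{DKS}, $\nu(a)$ is the image of $(2\pi\ay)^{-2}R\in H^1(\cC_a,\CC/\ZZ)$ in the Jacobian. Up to a sign convention, this is the holomorphic bundle underlying our flat one.

(ii) On the normalization of any component of $\cC_a$, the connection is logarithmic with purely imaginary residues, by \eqref{e8}. The degree of $\cL_a$ there is an integer equal to minus their sum, hence is zero. Moreover $\cC_a$ is $1$-connected. Indeed, if it is the sum of two nonzero effective divisors, their intersection number is the mixed area of their Newton polygons, which is positive since the Minkowski sum $\Delta$ is two-dimensional. On a $1$-connected curve in a smooth surface, a line bundle of degree zero on every component has $h^0\leq1$, with equality exactly when it is trivial \cite[\S II.12]{BHPV}. Finally, $h^0(\omega_{\cC_a}\otimes\cL_a)=g-1+h^0(\cL_a^{-1})$ by Riemann-Roch and duality.
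\end{proof}

\subsection{From sections to solutions and back}\label{S2c}

Let $\chi$ be a holomorphic section of $\cL$ over $\cC_a^*$. As $c_{k_\pm}$ are units, we can write it uniquely as $\sum_k\chi_k(z)x_2^k$, with $0\leq k<k_+-k_-$ and $\chi_k$ entire. Define the entire function
\begin{equation}\label{e9}
\psi_\chi(z):=\sum\Res\frac{\chi(z,x_2)}{F_a(-e^z,x_2)}\frac{dx_2}{x_2},
\end{equation}
the sum being over the roots $x_2\in\CC^*$ of the denominator. By \eqref{e6},
\begin{equation}\label{e10}
\hat{P}\psi_\chi=\psi_{P\chi}\quad\text{for every Laurent polynomial }P.
\end{equation}
In particular $\hat{F}_a\psi_\chi=0$.

Conversely, let $\psi$ be an entire solution. For each $z$, the rule $x_2^k\mapsto((-Y)^k\psi)(z)$ defines a functional on $\CC[x_2^{\pm1}]/(F_a(-e^z,x_2))$. The residue pairing on $\CC[x_1^{\pm1},x_2^{\pm1}]/(F_a)$ is perfect over $\CC[x_1^{\pm1}]$, so this functional is represented by a unique $\chi(z,\cdot)$. Uniqueness forces \eqref{e6}. Thus \emph{$\chi\mapsto\psi_\chi$ is a bijection from holomorphic sections to entire solutions}, and the $\chi_k$ are $\CC[e^{\pm z}]$-linear combinations of shifts of $\psi_\chi$.

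At a boundary point $p$, choose a lattice point $m_0$ on the corresponding edge. Write
\[
F_a=x^{m_0}f_p(t,w),\qquad\chi=x^{m_0}h_p\,e_p.
\]
Then $f_p$ is a local equation of $\cC_a$, and $h_p$ is a function on a punctured neighborhood of $p$ in $\cC_a$. Let $\cO_p:=\CC\{t,w-w_0\}/(f_p)$.

\begin{lem}\label{l3}
The solution $\psi_\chi$ is moderate if and only if $h_p\in\cO_p[t^{-1}]$ for all $p$. In that case:

\textup{(i)} If all $h_p\in t\cO_p$, then $\psi_\chi$ decays exponentially on $\RR$. Otherwise $\psi_\chi\notin L^2(\RR)$.

\textup{(ii)} If all $h_p\in\cO_p$, then $\psi_\chi$ has polynomial growth on $\RR$. Otherwise $e^{-\eta|r|}\psi_\chi\notin L^2(\RR)$ for small $\eta>0$.
\end{lem}

\begin{proof}
Fix a disc about $w_0$, of radius less than $1$, on whose closure $f_p(0,w)$ vanishes only at $w_0$. If $\psi_\chi$ is moderate, then so are the $\chi_k$. Hence $\sum_k\chi_kx_2^k/(x^{m_0}e_p)$ is $O(|t|^{-C})$ for $w$ in the disc and $z$ in a strip. Its Weierstrass remainder modulo $f_p$ is a polynomial in $w$ representing $h_p$. The coefficients are single-valued in $t$ and $O(|t|^{-C})$, hence meromorphic.

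Suppose now that all $h_p$ are meromorphic. When $\pm\Re z\gg0$, formula \eqref{e9} becomes a sum over the points $p$ with $\sigma=\pm1$:
\begin{equation}\label{e11}
\psi_\chi(z)=\sum_p\sum_{\zeta^d=1}\frac{\varepsilon_\zeta}{2\pi\ay d}\oint K(z,w)\,\frac{h_p}{f_p}(\zeta e^{-\sigma z/d},w)\,dw,
\end{equation}
with the integral taken around the disc. This is moderate.

Let $k=k_p$ be the largest integer $\leq1$ with $h_p\in t^k\cO_p$, and choose a representative $h_p=t^k\tilde{h}(t,w)$. For real $z=r$ we have $|K|\leq e^{|r|/2\pi d}$ on the contour. So the term of $p$ in \eqref{e11} equals
\begin{equation}\label{e12}
K(r,w_0)\,e^{-k|r|/d}\big(\gamma_k\,\pi_p(r)+O(e^{-|r|/2d})\big),
\end{equation}
where
\[
\gamma_k:=\frac{1}{d}\sum_\zeta\varepsilon_\zeta\zeta^k,\qquad\pi_p(r):=\Res_{w_0}\Big(e^{\ay r(w-w_0)/2\pi d}\,\frac{\tilde{h}(0,w)}{f_p(0,w)}\Big).
\]
As $\pi_p$ is a polynomial and $|K(r,w_0)|=1$, the first assertions of (i) and (ii) follow.

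If $k\leq0$, maximality of $k$ means that $\tilde{h}(0,w)/f_p(0,w)$ has a pole, so $\pi_p\neq0$. The Gauss sum $\gamma_k$ is also nonzero. Indeed, \eqref{e7} gives $|\gamma_k|=|\gamma_{k+\sigma n_1}|$ with $n_1$ prime to $d$, so the $\gamma_k$ all have the same modulus; and they do not all vanish. Finally, distinct points $p$ with the same $\sigma$ have distinct pairs $(n_1/d,w_0)$. Their functions $K(r,w_0)$ therefore have distinct real quadratic phases, and are orthonormal in the mean on a half-line. So the dominant terms among the \eqref{e12} cannot cancel in mean square, which gives the remaining assertions.
\end{proof}

\begin{thm}\label{t1}
For all $a\in\CC^g$ we have $V_a\cong H^0(\cC_a,\omega_{\cC_a}\otimes\cL_a)$. If $a\notin\cZ$, then $\dim V_a=g-1$. If $\chi$ trivializes $\cL_a$ and $\psi_a:=\psi_\chi$, then $\hat{P}_1\psi_a,\ldots,\hat{P}_g\psi_a$ is a basis of $V_a$.
\end{thm}

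\begin{proof}
The form $\varpi:=\Res\frac{dx_1\wedge dx_2}{x_1x_2F_a}$ generates $\omega_{\cC_a}$ on $\cC_a^*$, and $tx^{m_0}\varpi$ generates it at $p$. So $\chi\varpi$ is regular at $p$ exactly when $h_p\in t\cO_p$. The isomorphism now follows from Lemmas \ref{l1}(ii) and \ref{l3}(i), and the dimension from Lemma \ref{l2}. If $\chi$ is a trivialization, then $\hat{P}_j\psi_a\in V_a$ by \eqref{e10}, since $P_jx^{-m_0}$ is divisible by $t$. A relation $\hat{P}_\xi\psi_a=0$ would make $F_a$ divide $P_\xi$. Comparing Newton polygons, this forces $\xi=0$.
\end{proof}

\begin{rem}
For smooth, integrally tempered double covers of the $x_1$-line, the sum over sheets \eqref{e9} is the eigenfunction of \cite[\S3.2]{DKS}. Earlier instances appear in \cite{KS,MZ}.
\end{rem}

\subsection{Reality of the zeroes}\label{S2d}

\begin{thm}\label{t2}
Every $a\in\cZ$ lies in $\RR^g$ and is a simple zero.
\end{thm}

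\begin{proof}
Call a moderate function $\psi$ \emph{tame} if, on $\RR$, $U_m\psi$ has polynomial growth for all $m\in\Delta\cap\ZZ^2$ and exponential decay for interior $m$. By \eqref{e10} and Lemma \ref{l3}, $\psi_a$ is tame.

Let $\phi,\psi$ be tame, $m\in\Delta\cap\ZZ^2$, and $m'$ an interior lattice point. The moderate function $(U_m\phi)(z)\overline{(U_{m'}\psi)(\bar{z})}$ takes the value $(U_{m'}\phi)(r)\overline{(U_m\psi)(r)}$ at $z=r+2\pi\ay(m_2-m_2')$. It decays exponentially on this line and on $\RR$, hence between them by Phragm\'en-Lindel\"of. So we may shift the contour, and \eqref{e2} holds for tame functions whenever $P$ is supported in $\Delta$ and $Q$ in its interior.

Take $\xi=\Im a$. Then $\langle\hat{F}_{\Re a}\psi_a,\hat{P}_\xi\psi_a\rangle$ is real, so the imaginary part of $\langle\hat{F}_a\psi_a,\hat{P}_\xi\psi_a\rangle=0$ is $\|\hat{P}_\xi\psi_a\|^2$. By Theorem \ref{t1}, $\xi=0$.

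Next let $\xi\in\CC^g$, and suppose that $\cL$ is trivial on $\{F_a+\tau P_\xi=0\}$ over $\CC[\tau]/(\tau^2)$. Applying \eqref{e9} to a trivialization gives $\psi_a+\tau\psi'$ with $\hat{F}_a\psi'=-\hat{P}_\xi\psi_a$. Formulas \eqref{e10}--\eqref{e12} hold over $\CC[\tau]/(\tau^2)$ and show that $\psi'$ is tame. Since $a$ is real,
\[
\|\hat{P}_\xi\psi_a\|^2=-\langle\hat{F}_a\psi',\hat{P}_\xi\psi_a\rangle=-\langle\hat{P}_{\bar{\xi}}\psi',\hat{F}_a\psi_a\rangle=0,
\]
and again $\xi=0$.
\end{proof}

\section{The quantum curves as a Fredholm pencil}\label{S3}

\subsection{The domain and the index}\label{S3a}

Let $\sD\subset L^2(\RR)$ be the domain of the closure of $\hat{F}_0|_{\sS}$, a Hilbert space with $\|\psi\|_{\sD}^2:=\|\hat{F}_0\psi\|^2+\|\psi\|^2$.

\begin{prop}\label{p1}
Given $\eta>0$, $m\in\Delta\cap\ZZ^2$, and a real point $\mu$ in the interior of $\Delta$, there is a constant $C$ with
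\[
\|e^{-\eta|r|}U_m\psi\|\leq C\|\psi\|_{\sD}\quad\text{and}\quad\|E_\mu\psi\|\leq C\|\psi\|_{\sD}\qquad(\psi\in\sS).
\]
\end{prop}

\begin{proof}
We may take $\eta<\frac{1}{4(k_+-k_-)}$. Let $[b_-(k),b_+(k)]$ be the slice of $\Delta$ at height $k$. Put $W_k(r):=e^{b_\pm(k)r-\eta|r|}$ for $\pm r\geq0$, and $N(\psi):=\sum_{k=k_-}^{k_+}\|W_kY^k\psi\|$. For the first estimate it suffices to bound $N(\psi)$.

The right-hand boundary of $\Delta$ climbs from the bottom vertex $v$ to the top one in primitive steps $n^{(1)},n^{(2)},\ldots$. Listing the roots of its edge polynomials as $-q_i$, with multiplicity, set
\[
\textstyle F_+:=\text{const}\cdot x^v\prod_i(1+x^{n^{(i)}}/q_i).
\]
For the appropriate constant, $F_+$ agrees with $F_0$ along the right-hand boundary. Its other monomials lie strictly to the left of that boundary, at heights in $[k_-,k_+]$.

Conjugation by $e^{-\eta r}$ turns a factor $1+U_n/q$ into $1+e^{-\ay\vartheta}U_n/q$, where $\vartheta=2\pi\eta n_2\in(0,\tfrac{\pi}{2})$. As $U_n$ is symmetric,
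\[
\|(1+e^{-\ay\vartheta}U_n/q)\phi\|^2\geq(1-\cos\vartheta)\big(\|\phi\|^2+\|U_n\phi/q\|^2\big).
\]
The factors commute, so we can apply this to one after another. We get $\|e^{-\eta r}U_m\phi\|\leq C\|e^{-\eta r}\hat{F}_+\phi\|$ for each lattice point $m$ of the right-hand boundary. By \eqref{e1},
\begin{equation}\label{e13}
\|e^{(b_+(k)-\eta)r}Y^k\phi\|\leq C\|e^{-\eta r}\hat{F}_+\phi\|\qquad(k_-\leq k\leq k_+,\ \phi\in\sS).
\end{equation}

Take $\phi=\kappa\psi$ with $\kappa(z):=\pi^{-1/2}\int_{-\infty}^ze^{-s^2}ds$. On strips, $\kappa$ tends to $0$ on the left and to $1$ on the right faster than any exponential. Hence $e^{-\eta r}\kappa$ is bounded, and
\[
\textstyle e^{-\eta r}(\hat{F}_+\kappa-\kappa\hat{F}_0)=\sum_k\beta_k(r)Y^k\quad\text{with }\beta_k=o(W_k)\text{ as }|r|\to\infty.
\]
Add \eqref{e13} to its analogue for the left-hand boundary and $1-\kappa$. For a sufficiently large interval $I$, this gives
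\[
\textstyle N(\psi)\leq C\|\hat{F}_0\psi\|+\tfrac{1}{2}N(\psi)+C\sum_k\|Y^k\psi\|_{L^2(I)}.
\]
Lemma \ref{l1}(i) bounds the last sum, so $N(\psi)\leq C\|\psi\|_{\sD}$.

Finally, $\phi:=\psi/\cosh(\eta z)$ is holomorphic for $|\Im z|\leq2\pi(k_+-k_-)$. We have just bounded $\|E_\mu\phi\|$ at the vertices of $\Delta$, and \eqref{e1} extends the bound to all of $\Delta$. This bounds $\|E_\mu\psi\|$ whenever $\mu\pm(\eta,0)\in\Delta$.
\end{proof}

Thus $\hat{F}_0,\hat{P}_1,\ldots,\hat{P}_g$ extend to bounded operators $A_0,A_1,\ldots,A_g\colon\sD\to L^2(\RR)$, which still satisfy \eqref{e2} and \eqref{e3}. We write
\[
\textstyle A_\xi:=\sum_{j=1}^g\xi_jA_j,\qquad A(a):=A_0+\sum_{j=1}^ga_jA_j.
\]
For $j\geq1$, Proposition \ref{p1} shows that $e^{c|r|}A_j$ and $e^{c|\hat{y}|}A_j$ are bounded. So $A_j$ maps $\sD$ continuously into the Schwartz space, and stays bounded after composition with any power of the harmonic oscillator. Therefore
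\begin{equation}\label{e14}
A_1,\ldots,A_g\ \text{ belong to the Schatten class $S_p$ for every }p>0.
\end{equation}

\begin{prop}\label{p2}
Each $A(a)$ is Fredholm of index $1-g$, and the orthogonal complement of its range is $V_{\bar{a}}$. It is injective for $a\notin\cZ$, and has kernel $\CC\psi_a$ for $a\in\cZ$. The set $\cZ$ is closed and discrete, and for $a$ near $a_0\in\cZ$ we have
\begin{equation}\label{e15}
\|A(a)\psi\|\geq c|a-a_0|\,\|\psi\|_{\sD}.
\end{equation}
\end{prop}

\begin{proof}
The description of the cokernel is the definition of $V_{\bar{a}}$. Since $P_1=1$, \eqref{e3} shows that $A(a^\circ)$ is an isometry for $a^\circ:=(\ay,0,\ldots,0)$. Its cokernel has dimension $g-1$ by Theorems \ref{t1} and \ref{t2}. Every $A(a)$ is a compact perturbation of it, and so has the same index. By the same theorems, the kernel of $A(a)$ then has dimension $1$ on $\cZ$ and $0$ elsewhere. In particular $\cZ$ is closed.

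Let $a\in\cZ$ and $A(a)\psi=0$. Then $\psi\in V_a$, so $\psi=\psi_{\chi'}$ for some $\chi'$. By Proposition \ref{p1}, $e^{-\eta|r|}U_{m_0}\psi\in L^2$ for all $\eta>0$ and all boundary lattice points $m_0$. Lemma \ref{l3}(ii), applied to $x^{m_0}\chi'$, gives $\chi'/e_p\in\cO_p$. So $\chi'\in H^0(\cL_a)$, and $\psi$ is a multiple of $\psi_a$.

For \eqref{e15}, write $a=a_0+\xi$ and $\psi=\lambda\psi_{a_0}+\psi'$ with $\psi'\perp\psi_{a_0}$ in $\sD$. Then
\[
A(a)\psi=A(a_0)\psi'+\lambda A_\xi\psi_{a_0}+A_\xi\psi'.
\]
By Theorem \ref{t1} the first two terms are orthogonal, of norms at least $c\|\psi'\|_{\sD}$ and $c|\lambda||\xi|$. The third is $O(|\xi|\|\psi'\|_{\sD})$. This proves \eqref{e15}, and with it discreteness.
\end{proof}

\subsection{Lower bounds}\label{S3b}

We need estimates which are uniform in the direction $\xi$, although the Newton polygon of $P_\xi$ is not constant. They come from transplanting H\"ormander's commutator argument for differential operators with constant coefficients \cite{Ho}.

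\begin{lem}\label{l4}
For all $\psi\in\sD$, unit vectors $\xi\in\CC^g$, $L\geq1$, and $a\in\CC^g$:

\textup{(i)} $\sum_j|\xi_j|\,\|A_j\psi\|\leq CL^g\big(\|A_\xi\psi\|+e^{-cL}\|\psi\|_{\sD}\big)$;

\textup{(ii)} $|\langle A_0\psi,f\rangle|\leq C_fL^g\big(\|A_\xi\psi\|+e^{-cL}\|\psi\|_{\sD}\big)$ for each fixed $f\in\sS$;

\textup{(iii)} $\|A(a)\psi\|\geq c|\Im a|(1+|a|)^{-C}\|\psi\|_{\sD}$.
\end{lem}

\begin{proof}
We may assume that $\psi\in\sS$ and $\|\psi\|_{\sD}=1$.

(i) Let $Q_l$ and $\bar{Q}_l$ be the quantizations of $(x_2\partial_{x_2})^lP_\xi$ and of its conjugate. Then $[r,Q_l]=2\pi\ay Q_{l+1}$, and likewise for $\bar{Q}_l$. Using \eqref{e2} in $\langle[r,Q_l]\psi,Q_{l+1}\psi\rangle$, we get
\[
2\pi\ay\|Q_{l+1}\psi\|^2=\langle Q_l\psi,rQ_{l+1}\psi\rangle-\langle r\bar{Q}_{l+1}\psi,\bar{Q}_l\psi\rangle+2\pi\ay\langle\bar{Q}_{l+2}\psi,\bar{Q}_l\psi\rangle.
\]
Set $n_l:=\|Q_l\psi\|+e^{-cL}$, with $c$ small. Splitting the line at $|r|=L$, and using \eqref{e3} and the exponential decay of the $A_j\psi$, we bound both $\|rQ_{l+1}\psi\|$ and $\|r\bar{Q}_{l+1}\psi\|$ by $CLn_{l+1}$. Hence $n_{l+1}^2\leq Cn_l(Ln_{l+1}+n_{l+2})$. The ratios $\lambda_l:=n_{l+1}/n_l$ therefore satisfy
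\[
\lambda_l\leq C(L+\lambda_{l+1})\qquad(0\leq l<g).
\]
Let $n_{l_0}$ be the largest of $n_0,\ldots,n_{g-1}$. By \eqref{e4} and Vandermonde's determinant, each $\xi_jA_j$ is a fixed linear combination of $Q_0,\ldots,Q_{g-1}$. So the left side of (i), and also $n_g$, is at most $Cn_{l_0}$. It follows that $\lambda_l\leq C$ for some $l$ with $l_0\leq l<g$. All the earlier ratios are then at most $CL$, and $n_{l_0}\leq CL^gn_0$.

(ii) Choose $j$ with $|\xi_j|\geq g^{-1/2}$, and write $\langle A_0\psi,f\rangle=\langle A_j\psi,U_{-m^{(j)}}\hat{F}_0f\rangle$.

(iii) Let $\xi=\Im a/|\Im a|$ and $s:=\|A_\xi\psi\|$. By \eqref{e3}, $s\leq\|A(a)\psi\|/|\Im a|$. Optimizing $L$ in (i) gives $\|A_j\psi\|\leq Cs^{1/2}$ for some $j$. Every other $m^{(i)}$ lies strictly between $m^{(j)}$ and a real interior point of $\Delta$. So \eqref{e1} and Proposition \ref{p1} give $\|A_i\psi\|\leq Cs^\vartheta$ for all $i\geq1$, with a fixed $\vartheta\in(0,1)$. Thus
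\[
1=\|A(a^\circ)\psi\|\leq\|A(a)\psi\|+C(1+|a|)s^\vartheta.
\]
One of the two terms on the right is at least $\tfrac{1}{2}$, and (iii) follows in either case.
\end{proof}

\section{Completeness of the Slater determinants}\label{S4}

\subsection{The main result and the resolvent of the pencil}\label{S4a}

We regard $\bigwedge^gL^2(\RR)$ as the space of antisymmetric functions in $L^2(\RR^g)$. For $a\in\cZ$, the determinant $\Psi_a$ spans the line $\bigwedge^gV_a$.

\begin{thm}\label{t3}
If $f\in\bigwedge^gL^2(\RR)$ is orthogonal to $\Psi_a$ for all $a\in\cZ$, then $f=0$.
\end{thm}

For $a\notin\cZ$ we write $A=A(a)$ and introduce
\[
G:=A^*A,\qquad B:=G^{-1}A^*,\qquad\Pi:=1-AB.
\]
So $B$ is a left inverse of $A$, and $\Pi$ is the orthogonal projection to $V_{\bar{a}}$, of rank $g-1$. The role of the resolvent is played by the operators
\[
T_j:=A_jB\quad(1\leq j\leq g),\qquad T_\xi:=A_\xi B,\qquad S:=A_0B
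\]
on $L^2(\RR)$, which depend smoothly on $a\in\CC^g\setminus\cZ$. From $\partial B/\partial\bar{a}_k=G^{-1}A_k^*\Pi$ and $BB^*=G^{-1}$ we obtain
\begin{equation}\label{e16}
\sum_ja_jT_j=1-\Pi-S,\qquad\frac{\partial T_j}{\partial\bar{a}_k}=T_jT_k^*\Pi.
\end{equation}
In \S\ref{S4b} these identities are used to express $f$ as an integral over an arbitrarily distant shell in $\CC^g$. In \S\S\ref{S4c}--\ref{S4d} we show that the integral tends to zero.

\subsection{A residue formula}\label{S4b}

We use Andersson's formalism of weights \cite{An}. Let $\iota$ be contraction with $\sum_ja_j\partial/\partial a_j$. Then $\dd:=\iota-\db$ is an odd derivation on forms, with $\dd^2=0$. Put $b:=\partial\log|a|^2$ and $u:=\sum_{k=0}^{g-1}b\wedge(\db b)^k$, so that $\dd u=1$ away from the origin.

Fix a smooth function $\rho$ supported in the unit ball of $\CC^g$ and equal to $1$ near $0$, such that $\db\rho$ vanishes to infinite order on $\RR^g$. (Take an almost analytic extension of a cutoff function on $\RR^g$.) For $R\geq2$ set $\rho_R(a):=\rho(a/R)$ and
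\[
\Gamma_R:=\rho_R-\db\rho_R\wedge u.
\]
This smooth, compactly supported form satisfies $\dd\Gamma_R=0$, and $\int\Gamma_R=(2\pi\ay)^g$ by the Bochner-Martinelli formula. Since $u$ is scale-invariant, the component of bidegree $(j,j)$ obeys
\begin{equation}\label{e17}
|(\Gamma_R)_{j,j}|\leq C_NR^{-2j}\big(|\Im a|/R\big)^N\qquad(j\geq1,\ N\geq0).
\end{equation}

Now let $T:=\sum_jT_j\,da_j$. By \eqref{e16},
\[
\Theta:=1-\dd T=\Pi+\db T+S.
\]

\begin{lem}\label{l5}
Let $f$ be as in Theorem \ref{t3}, and $f'\in L^2(\RR^g)$. Then
\[
(2\pi\ay)^g\langle f,f'\rangle=\lim_{\tau\to0}\int_{\mathrm{dist}(a,\cZ)>\tau}\Gamma_R\wedge\langle\Theta^{\otimes g}f,f'\rangle.
\]
\end{lem}

\begin{proof}
The form $\Theta$ is even and $\dd$-closed. So $X:=\sum_{i=1}^g1^{\otimes(i-1)}\otimes T\otimes\Theta^{\otimes(g-i)}$ satisfies $\dd X=1-\Theta^{\otimes g}$, and off $\cZ$ we have
\[
\dd\big(\Gamma_R\wedge\langle Xf,f'\rangle\big)=\Gamma_R\wedge\big(\langle f,f'\rangle-\langle\Theta^{\otimes g}f,f'\rangle\big).
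\]
The top-degree part of the left side is $-d\alpha$, where $\alpha$ is the $(g,g-1)$-component of $\Gamma_R\wedge\langle Xf,f'\rangle$. By Stokes' theorem, it suffices to show that $\alpha=O(\tau^{2-2g})$ on the sphere $|a-a_0|=\tau$ about each of the finitely many $a_0\in\cZ$ with $|a_0|\leq R$.

On this sphere $B$, $T$ and $S$ are $O(\tau^{-1})$ by \eqref{e15}, and $\db T=O(\tau^{-2})$. As $a_0$ is real, \eqref{e17} disposes of all terms of $\alpha$ except
\[
\rho_R\,\big\langle\big(T\otimes(\db T)^{\otimes(g-1)}\big)f,f'\big\rangle.
\]
This is a priori $O(\tau^{1-2g})$, and we must gain one power of $\tau$. Let $\Pi_0$ be the orthogonal projection to $V_{a_0}$. A unit vector orthogonal to $V_{a_0}$ has the form $A(a_0)\psi=A(a)\psi+O(\tau)$, with $\|\psi\|_{\sD}\leq C$. Hence
\[
B(1-\Pi_0)=O(1),\qquad\Pi(1-\Pi_0)=O(\tau).
\]
By \eqref{e16}, both $T$ and $\db T$ gain a factor $\tau$ when composed with $1-\Pi_0$. But $\Pi_0^{\otimes g}f$ is the projection of $f$ to $\CC\Psi_{a_0}$, which vanishes. So $f$ is a sum of terms in each of which $1-\Pi_0$ acts on some tensor factor.
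\end{proof}

\subsection{A plurisubharmonic majorant}\label{S4c}

Lemma \ref{l4}(iii) bounds $T$ only by a large power of $|a|$, whereas we need it to behave, on average, almost like $|a|^{-1}$. The next result supplies the missing control. It rests on the fact that \eqref{e2} makes each $T_\xi$ nearly a normal operator. Note that $G-1$ is of trace class, by \eqref{e14} and $G(a^\circ)=1$.

\begin{prop}\label{p3}
Let $M\geq1$, and suppose that $e^{-M}\leq G\leq e^M$ on an open subset of $\CC^g$. There the smooth function
\[
\Phi:=\Tr\big(\tfrac{1}{2}(\log G)^2+(M+1)\log G\big)
\]
satisfies, for all $\xi\in\CC^g$ and $0<p\leq1$,
\[
\partial_\xi\db_\xi\Phi\geq\Tr(T_\xi^*T_\xi)\qquad\text{and}\qquad|\Phi|\leq C_pM^2(1+|a|)^{2p}.
\]
\end{prop}

\begin{proof}
Write $\Phi=\Tr\varphi(G)$. Let $\{u_i\}$ be an orthonormal eigenbasis of $G$ in $\sD$, with eigenvalues $s_i$. We have $|\varphi(s_i)|\leq CM^2\min(1,|s_i-1|)\leq CM^2|s_i-1|^p$. Since $G-1$ is a quadratic polynomial in $(a,\bar{a})$ with coefficients in $S_p$, the second estimate follows.

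The vectors $v_i:=s_i^{-1/2}Au_i$ form an orthonormal basis of the range of $A$, and $T_\xi v_i=s_i^{-1/2}A_\xi u_i$. Put
\[
t_{ij}:=\langle T_\xi v_j,v_i\rangle,\qquad\kappa_j:=\|\Pi T_\xi v_j\|^2,\qquad\ell_{ij}:=\log(s_i/s_j).
\]
As $T_\xi\Pi=0$, we have $\Tr(T_\xi^*T_\xi)=\sum|t_{ij}|^2+\sum\kappa_j$. This is finite, so all the sums below converge absolutely.

Now $\partial_\xi\Phi=\Tr(\varphi'(G)A^*A_\xi)$ and $\db_\xi G=A_\xi^*A$. Differentiating $\varphi'(G)$ under the Cauchy integral, with difference quotients read as derivatives when $s_i=s_j$, we get
\begin{align}
\partial_\xi\db_\xi\Phi&=\sum_j\varphi'(s_j)\|A_\xi u_j\|^2+\sum_{i,j}\frac{\varphi'(s_i)-\varphi'(s_j)}{s_i-s_j}\,s_is_j|t_{ij}|^2\notag\\
&=\sum_{i,j}\frac{\ell_{ij}}{e^{\ell_{ij}}-1}|t_{ij}|^2+\sum_j(\log s_j+M+1)\kappa_j.\label{e18}
\end{align}
Here we used $s\varphi'(s)=\log s+M+1$ and $\|A_\xi u_j\|^2=s_j(\sum_i|t_{ij}|^2+\kappa_j)$.

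Formula \eqref{e18} gives little weight to the entries with $s_i\gg s_j$. To recover them, observe that by \eqref{e2} and \eqref{e3},
\[
|\langle A_\xi\psi,A\psi'\rangle|=|\langle A(\bar{a})\psi,A_{\bar{\xi}}\psi'\rangle|\leq\|A\psi\|\,\|A_\xi\psi'\|\qquad(\psi,\psi'\in\sD).
\]
Taking $\psi=Bv$ and $\psi'=Bv_i$ gives $|\langle T_\xi v,v_i\rangle|\leq\|v\|\,\|T_\xi v_i\|$ for all $v$. That is,
\[
\textstyle\sum_j|t_{ij}|^2\leq\sum_j|t_{ji}|^2+\kappa_i.
\]
Multiply this by $\tfrac{1}{2}(\log s_i+M)\geq0$ and sum over $i$, to obtain
\[
\textstyle\sum_{i,j}\tfrac{1}{2}\ell_{ij}|t_{ij}|^2\leq\sum_i\tfrac{1}{2}(\log s_i+M)\kappa_i\leq\sum_i(\log s_i+M)\kappa_i.
\]
Substituting into \eqref{e18}, we conclude by the elementary inequality
\[
\frac{\ell}{e^\ell-1}+\frac{\ell}{2}=\frac{\ell}{2}\coth\frac{\ell}{2}\geq1.\qedhere
\]
\end{proof}

We shall combine this with the inequality of Chern, Levine and Nirenberg \cite{CLN}, in the following form. Let $\Phi$ be smooth and plurisubharmonic on a ball of radius $2\varrho$ in $\CC^g$, and let $e_k$ be the $k^{\text{th}}$ elementary symmetric function of the eigenvalues of its complex Hessian. Then, integrating over the concentric ball of radius $\varrho$,
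\begin{equation}\label{e19}
\textstyle\int e_k\,d\mathrm{vol}\leq C\varrho^{2g-2k}(\sup|\Phi|)^k\qquad(0\leq k\leq g),
\end{equation}
with $C$ depending only on $g$.

\subsection{The estimate at infinity}\label{S4d}

\begin{proof}[Proof of Theorem \ref{t3}]
Take $f'=f_1\otimes\cdots\otimes f_g$ with $f_i\in\sS$. Such vectors span a dense subspace of $L^2(\RR^g)$. So by Lemma \ref{l5} it is enough to show that the top-degree part of $\Gamma_R\wedge\langle\Theta^{\otimes g}f,f'\rangle$ tends to zero in $L^1$ as $R\to\infty$.

By \eqref{e16} we have $\Pi+\db T=(\Pi+\db T)\Pi$. Since \emph{$\Pi$ has rank $g-1$ and $f$ is antisymmetric in $g$ variables}, it follows that $(\Pi+\db T)^{\otimes g}f=0$. Hence only those terms of $\Theta^{\otimes g}$ survive which contain $S$. Consider one of them, with $k$ factors $\db T$, $s\geq1$ factors $S$, and the remaining factors $\Pi$. Its matrix coefficient $\omega$ is a $(k,k)$-form with $k<g$, and is to be multiplied by $(\Gamma_R)_{g-k,g-k}$.

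Up to a null set, the ball $|a|\leq R$ is the union of the slabs $\delta R\leq|\Im a|\leq2\delta R$, for $\delta=\frac{1}{2},\frac{1}{4},\ldots$. Cover such a slab by $O(\delta^{-2g})$ balls of radius $\varrho=\delta R/4$ centered in it. On the doubled balls $|\Im a|\geq\delta R/2$. So by Lemma \ref{l4}(iii), Proposition \ref{p3} applies there with $M=C\log(R/\delta)$. Put $\Phi_R:=\Phi+|a|^2/R^2$. For every $\varepsilon>0$,
\begin{equation}\label{e20}
M+\sup|\Phi_R|\leq C_\varepsilon(R/\delta)^\varepsilon.
\end{equation}

At a given point, let $\lambda_1\geq\cdots\geq\lambda_g$ be the eigenvalues of the complex Hessian of $\Phi_R$, and $\xi^1,\ldots,\xi^g$ corresponding orthonormal directions. Then $\|T_{\xi^j}\|^2+R^{-2}\leq\lambda_j$. In these coordinates, \eqref{e16} bounds the coefficient of $d\bar{a}_l\wedge da_j$ in $\db T$ by $(\lambda_j\lambda_l)^{1/2}$. No differential can repeat in a wedge product, so the $k$ factors $\db T$ together contribute at most $C\lambda_1\cdots\lambda_k$.

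A factor $S$ in the $i^{\text{th}}$ place contributes $\|S^*f_i\|$. To estimate it, apply Lemma \ref{l4}(ii) to $\psi=Bv$, using the \emph{last} direction $\xi^g$ and $L=1+c^{-1}(M+\log R)$. Since $\|B\|\leq e^{M/2}$, we get
\[
\|S^*f_i\|\leq CM^g\big(\|T_{\xi^g}\|+R^{-1}\big)\leq CM^g\lambda_g^{1/2}.
\]
As $k+s\leq g$, it follows that
\[
|\omega|\leq CM^{g^2}\lambda_1\cdots\lambda_k\,\lambda_g^{s/2}\leq CM^{g^2}(e_k\,e_{k+s})^{1/2}.
\]
By Cauchy-Schwarz, \eqref{e19} and \eqref{e20}, the integral of $|\omega|$ over one of our balls is at most $C(R/\delta)^{1/2}R^{2g-2k-s}$. Now multiply by \eqref{e17}, with $j=g-k$ and $N=2g+1$, and sum over balls and slabs. The result is
\[
\int\big|(\Gamma_R)_{g-k,g-k}\wedge\omega\big|\leq C\sum_\delta\delta^{1/2}R^{1/2-s}\leq CR^{-1/2},
\]
because $s\geq1$. Letting $R\to\infty$ gives $\langle f,f'\rangle=0$.
\end{proof}

\subsection{The Hamiltonians and their spectrum}\label{S4e}

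Let $\hat{D}_0,\ldots,\hat{D}_g$ be the quantizations of the determinants of \S\ref{S1}, with the $i^{\text{th}}$ row acting on the variable $r_i$. They commute on the algebraic tensor power $\sS^{\otimes g}$, and exchange its symmetric part $\Sym^g\sS$ with its antisymmetric part. They extend to bounded maps $\sD^{\otimes g}\to L^2(\RR^g)$.

\begin{thm}\label{t4}
The $\{\Psi_a\}_{a\in\cZ}$ are an orthogonal basis of $\bigwedge^gL^2(\RR)$. The rule
\[
H_k(\hat{D}_0\phi):=\hat{D}_k\phi\qquad(\phi\in\Sym^g\sS)
\]
gives a well-defined operator on a dense subspace. Its closure is the self-adjoint operator $\Psi_a\mapsto a_k\Psi_a$.
\end{thm}

\begin{proof}
Let $a\in\cZ$. By column operations, $D_k-a_kD_0$ is the determinant $D_0$ with $-F_a$ in place of $P_k$. So every term of $\hat{D}_k-a_k\hat{D}_0$ has $A(a)$ as one tensor factor. This operator kills $\psi_a$, and its range is orthogonal to $V_a$. Therefore
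\begin{equation}\label{e21}
\begin{gathered}
\hat{D}_0\psi_a^{\otimes g}=\Psi_a,\qquad\hat{D}_k\psi_a^{\otimes g}=a_k\Psi_a,\\
\langle\hat{D}_k\phi,\Psi_a\rangle=a_k\langle\hat{D}_0\phi,\Psi_a\rangle\qquad(\phi\in\sD^{\otimes g}).
\end{gathered}
\end{equation}
Taking $\phi=\psi_{a'}^{\otimes g}$ shows that $\Psi_{a'}\perp\Psi_a$ for $a'\neq a$. With Theorem \ref{t3}, we have an orthogonal basis.

Since $\cZ\subset\RR^g$, the diagonal operator $\Psi_a\mapsto a_k\Psi_a$ is self-adjoint on its maximal domain. By \eqref{e21}, its graph contains all pairs $(\hat{D}_0\phi,\hat{D}_k\phi)$. Conversely, approximating $\psi_a$ in $\sD$ by elements of $\sS$ shows that the closure of the graph of $H_k$ contains every $(\Psi_a,a_k\Psi_a)$. So the two closed operators coincide.
\end{proof}

As $\cZ$ is closed and discrete, this completes the proof of Theorem B. In particular, the normal function has infinitely many zeroes. More is true.

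\begin{cor}\label{c1}
The set $\cZ$ is Zariski dense in $\CC^g$.
\end{cor}

\begin{proof}
Suppose that a polynomial $Q$ of degree at most $2n$ vanishes on $\cZ$. A product of an even number of the $\hat{D}_k$ preserves $\Sym^g\sS$. So we may apply $Q(H_1,\ldots,H_g)=0$ to $\hat{D}_0^{2n+1}\phi$, where $\phi:=e^{-\sum r_i^2}$. We find that the quantization of the Laurent polynomial $D_0^{2n+1}Q(D_1/D_0,\ldots,D_g/D_0)$ kills $\phi$. Distinct monomials send $\phi$ to linearly independent functions, so this Laurent polynomial is zero. For general $a$ the curve $\cC_a^*$ is reduced, and the $P_j$ are independent functions on it. It then contains $g$ points with $D_0\neq0$, at which $D_k/D_0=a_k$. Hence $Q=0$.
\end{proof}

\begin{cor}\label{c2}
Let $\Delta$ be any reflexive polygon, and $F_0=\sum_m\alpha_mx^m$ the integrally tempered polynomial with constant term $0$ and vertex coefficients $1$. Then $\sum_m\alpha_mE_m$ is essentially self-adjoint on $\sS$. Its spectrum is simple, and equals $\{a\mid\cC_a\text{ is smooth and }\nu(a)=0\}$.
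\end{cor}

\begin{proof}
The nonzero lattice points of $\Delta$ are primitive, so the operator is $-\hat{F}_0=H_1$, whose spectrum is $\cZ$. It remains to see that $\cC_a$ is smooth for $a\in\cZ$. Normalize $\psi_a$, and let $\mu_1,\mu_2$ be the expectations of $r$ and $\hat{y}$ in this state. Jensen's inequality is strict here, since $m_1r+m_2\hat{y}$ has no eigenvectors, and gives
\[
\textstyle a=\sum_m\alpha_m\|E_{m/2}\psi_a\|^2>F_0(e^{\mu_1},e^{\mu_2})\geq\min F_0(\RR_{>0}^2).
\]
Beyond this conifold value the fibers are smooth \cite[\S3.1]{DKS}.
\end{proof}

\begin{rem}
(i) By Theorem A, the symmetric operator $\hat{F}_a|_{\sS}$, for real $a$, has deficiency indices $(g-1,g-1)$. So a single quantum curve is essentially self-adjoint only in genus one, where its closure is the Friedrichs extension used in \cite{LST,DKS}. Theorem B shows that no choice of extension is needed once one passes to $g$ fermions.

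(ii) When $\Delta\subset\RR\times[-1,1]$, the operator $\hat{D}_0$ in these coordinates is multiplication by a monomial times $\prod_{i<j}(e^{r_i}-e^{r_j})$. Theorem \ref{t4} then says that the products $\psi_a(r_1)\cdots\psi_a(r_g)$ of Baxter functions form an orthogonal basis of the symmetric functions for the measure $|D_0|^2dr$. This is a measure of Sklyanin type, as in the separation of variables for the relativistic Toda chain and related hyperelliptic models \cite{KLS,Sm}. Orthogonal bases of such product form were obtained in finite dimensions, for Heine-Stieltjes problems, by Felder and Willwacher \cite{FW}.
\end{rem}

\begin{thebibliography}{BHPV}

\bibitem[An]{An} M. Andersson, \emph{Integral representation with weights I}, Math. Ann. 326 (2003), 1--18.

\bibitem[BT]{BT} O. Babelon and M. Talon, \emph{Riemann surfaces, separation of variables and classical and quantum integrability}, arXiv:hep-th/0209071.

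\bibitem[BHPV]{BHPV} W. Barth, K. Hulek, C. Peters, and A. Van de Ven, \emph{Compact complex surfaces}, 2nd ed., Springer, 2004.

\bibitem[Be]{Be} A. Beilinson, \emph{Higher regulators and values of $L$-functions of curves}, Funct. Anal. Appl. 14 (1980), 116--118.

\bibitem[BSS]{BSS} J. Borcea, B. Shapiro, and M. Shapiro, \emph{On eigenvalues of rectangular matrices}, arXiv:0711.3609.

\bibitem[CLN]{CLN} S. S. Chern, H. Levine, and L. Nirenberg, \emph{Intrinsic norms on a complex manifold}, in ``Global Analysis (Papers in Honor of K. Kodaira)'', Univ. Tokyo Press, 1969, 119--139.

\bibitem[CGM]{CGM} S. Codesido, A. Grassi, and M. Mari\~no, \emph{Spectral theory and mirror curves of higher genus}, Ann. Henri Poincar\'e 18 (2017), 559--622.

\bibitem[De]{De} P. Deligne, \emph{Le symbole mod\'er\'e}, Publ. Math. IH\'ES 73 (1991), 147--181.

\bibitem[DKS]{DKS} C. Doran, M. Kerr, and S. Sinha Babu, \emph{$K_2$ and quantum curves}, arXiv:2110.08482.

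\bibitem[ER]{ER} B. Enriquez and V. Rubtsov, \emph{Commuting families in skew fields and quantization of Beauville's fibration}, arXiv:math/0112276.

\bibitem[FW]{FW} G. Felder and T. Willwacher, \emph{Jointly orthogonal polynomials}, arXiv:1304.4482.

\bibitem[FHM]{FHM} S. Franco, Y. Hatsuda, and M. Mari\~no, \emph{Exact quantization conditions for cluster integrable systems}, arXiv:1512.03061.

\bibitem[GK]{GK} A. Goncharov and R. Kenyon, \emph{Dimers and cluster integrable systems}, Ann. Sci. \'Ec. Norm. Sup\'er. 46 (2013), 747--813.

\bibitem[GHM]{GHM} A. Grassi, Y. Hatsuda, and M. Mari\~no, \emph{Topological strings from quantum mechanics}, Ann. Henri Poincar\'e 17 (2016), 3177--3235.

\bibitem[H\"o]{Ho} L. H\"ormander, \emph{On the theory of general partial differential operators}, Acta Math. 94 (1955), 161--248.

\bibitem[KS]{KS} R. Kashaev and S. Sergeev, \emph{Spectral equations for the modular oscillator}, Rev. Math. Phys. 30 (2018), 1840009.

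\bibitem[KLS]{KLS} S. Kharchev, D. Lebedev, and M. Semenov-Tian-Shansky, \emph{Unitary representations of $U_q(\mathfrak{sl}(2,\RR))$, the modular double, and the multiparticle $q$-deformed Toda chains}, arXiv:hep-th/0102180.

\bibitem[LST]{LST} A. Laptev, L. Schimmer, and L. Takhtajan, \emph{Weyl type asymptotics and bounds for the eigenvalues of functional-difference operators for mirror curves}, Geom. Funct. Anal. 26 (2016), 288--305.

\bibitem[MZ]{MZ} M. Mari\~no and S. Zakany, \emph{Wavefunctions, integrability, and open strings}, arXiv:1706.07402.

\bibitem[Sm]{Sm} F. Smirnov, \emph{Dual Baxter equations and quantization of affine Jacobian}, arXiv:math-ph/0001032.

\bibitem[Za]{Za} S. Zakany, \emph{Quantized mirror curves and resummed WKB}, J. High Energy Phys. 2019, no. 5, 114.

\end{thebibliography}
\end{document}
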